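\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\bD}{\mathbf D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{theorem}{Theorem}

\title[Rough nontrapping obstacles and metrics]{Sharp resonance free regions for rough nontrapping obstacles and metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Dirichlet resonances outside an obstacle, for a metric which is Euclidean near infinity, when the obstacle and the metric are only of class $C^s$ for some $s>1$. If no ray is trapped, then at high frequency there are no resonances with $\im\lambda\ge-M\log\re\lambda$, for any $M<(s-1)/T$. Here $T$ is the length of the longest ray which begins and ends on the obstacle or on the singular support of the metric. The constant is optimal for every $s$ and in every dimension $n\ge2$. In particular there are no long living resonances, which proves a conjecture of Datchev, Kang, and Kessler.
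\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $n\ge2$ and $s>1$. Let $\mathcal O\subset\R^n$ be the closure of a bounded open set (possibly empty) with $C^s$ boundary $\Sigma$, let $\Omega=\R^n\setminus\mathcal O$, and let $g$ be a $C^s$ Riemannian metric on $\R^n$ which is Euclidean outside a compact set. For integer $s$, $C^s$ stands for $C^{s-1,1}$.

Write $\nu$ for the Euclidean unit normal to $\Sigma$ pointing into $\Omega$, regarded as a covector. A \emph{ray} is a Lipschitz curve $x(t)$ in $\overline\Omega$, together with a function $\xi(t)$ of locally bounded variation, such that
\begin{equation}\label{e:ray}
\dot x=g(x)^{-1}\xi\ \text{ and }\ |\xi|_g=1\ \text{ a.e.},\qquad d\xi=-\tfrac12\partial_x|\xi|_g^2\,dt+\nu(x)\,d\mu,
\end{equation}
for some measure $\mu\ge0$ supported in $\{t:x(t)\in\Sigma\}$ (compare Schatzman \cite{sch}). Thus a ray is a unit speed geodesic which the boundary may push but not pull. For smooth data this is the usual notion: rays reflect specularly, pass straight through diffractive points, and glide along concave parts of the obstacle. For rough data rays may branch, and all branches count.

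We call $(\Omega,g)$ \emph{nontrapping} if the rays contained in any given ball have bounded length. By compactness, it is the same to ask that every ray defined on all of $\R$ be unbounded. Fix a compact set $K\supset\mathcal O$ outside of which $g$ is $C^\infty$, and put
\[
T=\sup\{\text{lengths of rays with both endpoints in }K\}.
\]
This is finite if $(\Omega,g)$ is nontrapping. Let $\Delta_g\ge0$ be the Dirichlet Laplacian on $(\Omega,g)$. As an operator $L^2_{\rm comp}\to L^2_{\rm loc}$, the resolvent $R(\lambda)=(\Delta_g-\lambda^2)^{-1}$ extends meromorphically from $\im\lambda>0$ to $\re\lambda>0$, and the \emph{resonances} are its poles.

\begin{theorem}
Let $(\Omega,g)$ be nontrapping, let $\chi\in C_c^\infty(\R^n)$, and let $M>0$ satisfy
\[
MT<s-1.
\]
Then there is $C>0$ such that the region
\begin{equation}\label{e:region}
\re\lambda\ge C,\qquad -M\log\re\lambda\le\im\lambda\le0
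\end{equation}
contains no resonances, and in this region
\begin{equation}\label{e:res}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{-1}e^{C|\im\lambda|}.
\end{equation}
If $g$ is only $C^1$ (and $\Sigma$ is still $C^s$), the same conclusions hold in $\{\re\lambda\ge C,\ -M\le\im\lambda\le0\}$ for every $M>0$.
\end{theorem}

The constant $(s-1)/T$ cannot be increased. In \S\ref{s:3} we construct, for every $n$ and $s$, a nontrapping $C^s$ metric on $\R^n$ with a sequence of resonances satisfying
\[
\im\lambda_k=-\frac{s-1}T\log\re\lambda_k-\log\log\re\lambda_k+O(1).
\]
For $C^1$ metrics, the same construction shows that $|\im\lambda_k|$ can tend to infinity arbitrarily slowly.

Datchev, Kang, and Kessler \cite{dkk} found nontrapping $C^{1,1}$ surfaces with a cusp which have \emph{long living} resonances, that is, infinitely many resonances in a horizontal strip. They conjectured that this cannot happen for nontrapping perturbations of the Euclidean metric with $C^{1,\alpha}$ jump singularities. The Theorem proves this, with no assumption on the structure of the singularities and with obstacles allowed.

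Two special cases with Euclidean $g$ may be worth recording. If $\mathcal O\subset B(0,R)$ is star shaped about the origin, then $d(x\cdot\xi)\ge dt$ along rays, so $T\le2R$. The classical resonance free strip of Lax, Morawetz, and Phillips \cite{lmp} therefore widens to a logarithmic region as soon as the normal is H\"older continuous. If $\mathcal O$ is strictly convex then $T=0$, and every $M$ is allowed, however close $s$ is to $1$.

For $C^\infty$ data every $M$ is allowed too, and the Theorem is then classical. It follows from the work of Lax and Phillips \cite{lp} and Vainberg \cite{v} together with the propagation of singularities of Melrose and Sj\"ostrand \cite{ms}. Below $C^\infty$, the main tool for general geometries with boundary has been semiclassical measures. See G\'erard and Leichtnam \cite{gl} for the transport equation at a $C^{1,1}$ boundary, Burq \cite{b97} for propagation with $C^2$ metrics and $C^3$ boundaries, and Burq \cite{b02} for resolvent estimates. The strongest such result we know is due to Burq, Dehman, and Le Rousseau \cite{bdl}, who prove propagation of measures and observability for $C^1$ metrics and $C^2$ boundaries. For $C^2$ boundaries, the last assertion of the Theorem can presumably be deduced from their work. Measures do not detect gains of powers of $|\lambda|$, however, and so they give no logarithmic region. We know of no earlier logarithmic region for general nontrapping obstacles of a specified finite regularity.

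Logarithmic regions are known when the singularities have a special structure. For cone points see Baskin and Wunsch \cite{bw}, Galkowski \cite{g}, and Hillairet and Wunsch \cite{hw}. The result nearest to ours is that of Gannot and Wunsch \cite{gw}. They treat semiclassical potentials which are conormal to a hypersurface and have a unique classical flow, and they prove optimality in dimension one. For a singularity like $|x_1|^s$, their constant is $s$ divided by a travel time. The loss from $s$ to $s-1$ in our setting comes from small reflections adding up coherently, as in \S\ref{s:3}. In the absence of a boundary, propagation of Sobolev regularity for rough coefficients is studied by Taylor \cite{t} and Rozendaal \cite{r}, and in the conormal case by de Hoop, Uhlmann, and Vasy \cite{duv}.

Our proof uses no propagation theorem. Following Martinez \cite{m} and Sj\"ostrand and Zworski \cite{sz07}, we conjugate the complex scaled operator by a weight $e^{\tau G}$, with $\tau$ of size up to $\log|\lambda|$. Following Morawetz, Ralston, and Strauss \cite{mrs}, we take the escape function $G$ monotone at reflections. We arrange that $G$ varies by little more than $T$ over $K$. Errors due to roughness then have size about $|\lambda|^{1-s}e^{\tau T}$, which explains the constant. The main difficulty is to show that the boundary term still has a good sign when $\Sigma$ is rough and the weight is this large (Lemma \ref{l:main}). We do this by removing a tangential part of the weight first, so that what is left can be computed to leading order in a half space.

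Some questions remain. The examples of \S\ref{s:3} have no obstacle, and we do not know whether $(s-1)/T$ is optimal for obstacles when $g$ is Euclidean. Our method also does not treat boundaries which are only $C^1$, or the Neumann condition.

\section{Proof of Theorem}

Choose $R_0<R_1$ such that $K\subset B(0,R_0)$, $g$ is Euclidean outside $B(0,R_0)$, and $\supp\chi\subset B(0,R_1)$. Put $R=3R_1$. Let $V$ be the Hamilton vector field of $\frac12|\xi|_g^2$, which is continuous, and let
\[
Z_1=\{(x,\xi):x\in\overline\Omega,\ |x|\le R,\ |\xi|_g=1\},\qquad Z_2=\{(x,\xi):x\in\Sigma,\ |\xi|_g\le1\}.
\]

\begin{lem}\label{l:escape}
For any $\eps,\eps_1>0$ there are a real $G\in C_c^\infty(\R^{2n})$ and a neighborhood $\cU$ of $K$ such that
\begin{equation}\label{e:G}
VG\le-1\ \text{ on }Z_1,\qquad \nu\cdot\partial_\xi G<0\ \text{ on }Z_2,\qquad 0\le G\le T+\eps\ \text{ on }\cU\times\R^n.
\end{equation}
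Moreover, if $x\in\Sigma$ and a line parallel to $\nu(x)$ meets $\{|\xi|_g\le1\}$ in a chord (possibly a point), then the maximum of $G(x,\cdot)$ on the line exceeds its maximum on the chord by at most $\eps_1$.
\end{lem}

\begin{proof}
We maximize over approximate trajectories, as in the construction of Lyapunov functions for cone fields \cite{bs}. Put $V_1=V$ and $V_2=(0,\nu(x))$, extending $\nu$ continuously. A \emph{$d$-chain} is a continuous path in $\R^{2n}$ made of finitely many segments, each of which has velocity $V_i(\rho_*)$ and lies in the open ball $B(\rho_*,d)$, for some $i\in\{1,2\}$ and $\rho_*\in Z_i$. Its \emph{duration} is the total parameter length of the segments with $i=1$. A single point is a chain of duration $0$.

We claim that for small $d$ all durations are bounded by some $T_1$, and that chains with both ends over the open $d$-neighborhood $K_d$ of $K$ have duration at most $T+\eps/2$. Let $X$ be a smooth compactly supported vector field with $X\cdot\nu\ge2$ on $\Sigma$. For small $d$, the function $X(x)\cdot\xi$ increases at rate at least $1$ on segments with $i=2$, and changes at a bounded rate on the others. Hence
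\begin{equation}\label{e:param}
\text{parameter length}\le C(1+\text{duration}).
\end{equation}

Consider $d_k$-chains with $d_k\to0$ and durations tending to $l\in(0,\infty]$. Along a subsequence they converge locally uniformly to a path $\rho(\varsigma)$ in $Z_1\cup Z_2$, and the indicator functions of the two types of segments converge weakly to functions $a_1,a_2\ge0$. We have $\rho'=a_1V_1(\rho)+a_2V_2(\rho)$, and $a_i=0$ almost everywhere on $\{\rho\notin Z_i\}$. By \eqref{e:param}, the range of $t(\varsigma)=\int_0^\varsigma a_1$ has length $l$. Reparametrize by $t$, and let $\mu$ be the pushforward of $a_2\,d\varsigma$. Since $x$ is constant on each interval where $t$ is constant, this gives a ray of length $l$ in $\{|x|\le R\}$. So $l<\infty$ by nontrapping, and $l\le T$ if the ends of the chains lie over $K_{d_k}$. The claim follows.

Fix such a $d$. Let $G_0(\rho)$ be the supremum, over chains starting at $\rho$, of the duration, reduced by $T_1$ if the chain does not end over $K_d$. Then $G_0$ is bounded, and $0\le G_0\le T+\eps/2$ over $K_d$. It is lower semicontinuous, because small translates of a chain are chains. Concatenation gives
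\[
G_0(\rho+\varsigma V_i(\rho_*))\le G_0(\rho)-\varsigma\mathbf 1_{i=1}
\]
for $\rho_*\in Z_i$, $|\rho-\rho_*|\le d/2$, and small $\varsigma>0$. So the mollification $G_1$ of $G_0$ at scale $d/2$ satisfies $V_1G_1\le-1$ on $Z_1$, $V_2G_1\le0$ on $Z_2$, and $0\le G_1\le T+\eps/2$ over $\cU=K_{d/2}$.

For $C$ large and $0<\eps''\ll\eps'\ll\eps$, the function $(1+\eps')G_1+\eps''(C-X\cdot\xi)$ satisfies \eqref{e:G} in $|\xi|_g\le2$. Multiply it by a cutoff with values in $[0,1]$ which equals $1$ near $\{|x|\le R,\ |\xi|_g\le1\}$ and is supported in $|\xi|_g^2\le1+d'$. The points of a line which lie in this support are within $O(\sqrt{d'})$ of the chord, so the last assertion holds for small $d'$.
\end{proof}

We next recall complex scaling. Let $F$ be smooth and convex, with $F=0$ near $\overline{B(0,R_1)}$ and $\nabla F=(\tan\theta_0)x$ for $|x|\ge R$, where $\theta_0>0$ is so small that $F''\le1/2$. Let $\Delta_F$ have the same domain as $\Delta_g$, and equal $\Delta_g$ in $B(0,R_1)$ and $-((1+iF'')^{-1}\partial_x)^2$ outside $B(0,R_0)$. For $|\arg\lambda|<\theta_0$, the operator $\Delta_F-\lambda^2$ is Fredholm of index zero. It is invertible exactly when $\lambda$ is not a resonance, and then $\chi R(\lambda)\chi=\chi(\Delta_F-\lambda^2)^{-1}\chi$. See \cite{sz91}, \cite[\S4.5]{dz}, and, for all parities of $n$, \cite{sj}. These results hold for black boxes, so they need no smoothness in $B(0,R_0)$.

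Put $\kappa=\sqrt{\det g}$ and $D=-i\partial$. For $h>0$ and $z\in\mathbb C$ let
\[
P=P(z)=\kappa(h^2\Delta_F-z)=hD\cdot A\,hD+hA_1\cdot hD-z\kappa,\qquad p=A\xi\cdot\xi-\kappa.
\]
In $B(0,R_1)$ we have $A=\kappa g^{-1}$ and $A_1=0$. Outside $B(0,R_0)$ we have $A=(1+iF'')^{-2}$, and $A_1\in C_c^\infty$. Thus $\im A\le0$, and $|p|\ge\langle\xi\rangle^2/C$ outside a compact set. Where $|x|>R_0$, the function $\im p$ vanishes only if $F''\xi=0$, and then $d\im p=0$. Also $\re p=|\xi|^2-1+O(|F''\xi|^2)$ there. Therefore
\begin{equation}\label{e:char}
p=0\quad\Longrightarrow\quad|x|\le R,\quad|\xi|_g=1,\quad H_p=2\kappa V.
\end{equation}
We write $\|u\|_{H_h^k}=\|\langle hD\rangle^ku\|_{L^2}$, and extend functions on $\Omega$ by zero.

\begin{prop}\label{p:main}
Let $0<\eps<1$. There are $\tau_0\ge1$ and $C,h_0>0$ such that, if $0<h<h_0$ and
\begin{equation}\label{e:range}
\tau_0\le\tau\le\frac{s-1}{T+2\eps}\log\frac1h,\qquad|z-1|\le3h\tau,\qquad\im z\ge-2(1-\eps)h\tau,
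\end{equation}
then every $u\in H_0^1(\Omega)$ with $v:=(Pu)|_\Omega\in L^2$ satisfies
\[
\|u\|_{H_h^1}\le Ch^{-1}e^{C\tau}\|v\|.
\]
If $g$ is only $C^1$, this holds for $\tau$ in any fixed interval $[\tau_0,\tau_1]$, with $h_0$ depending on $\tau_1$.
\end{prop}

We now fix the parameters of the proof. If $g$ is only $C^1$, we first decrease $s$ so that $s<2$. Put
\[
\sigma=s-1,\qquad\alpha=\min(\sigma,1),\qquad T'=T+\eps,\qquad c=\tfrac12\min\Big(\alpha,\frac{\sigma\eps}{T+2\eps}\Big).
\]
We write $O_*(\cdot)$ for a bound which holds up to a constant times a power of $\log(1/h)$. By \eqref{e:range},
\begin{equation}\label{e:small}
O_*(h^\alpha+h^\sigma e^{\tau T'})=O(h^c).
\end{equation}
Let $L=h^{-\delta}$. Below, $C_n$ denotes finitely many exponents which depend only on $n$, and we fix $\delta>0$ so small that $h^cL^{C_n}\to0$ for all of them. Then we fix $\eps_1$ so small that \eqref{e:range} implies
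\begin{equation}\label{e:slack}
e^{\eps_1\tau}\le L^{1/10}.
\end{equation}
Finally we take $G$ from Lemma \ref{l:escape} and put $W=\Op(e^{\tau G})$, where $\Op(a)=a(x,hD)$. Multiplicative constants, including those implied by $\lesssim$, may depend on these choices, but not on $h$, $\tau$, $z$, or $u$. Throughout, $h$ is sufficiently small.

We need the Rellich--Ne\v cas estimate \cite[Chapter 5]{n}, \cite[Theorem 4.24]{mcl}. It says that if $A$ is real symmetric, Lipschitz and elliptic, and $u\in H^1$ vanishes on the boundary of a Lipschitz domain within a ball of radius $2$, then the $L^2$ norm of the conormal derivative within the concentric ball of radius $1$ is at most $C(\|u\|_{H^1}+\|\operatorname{div}A\nabla u\|_{L^2})$. Here $C$ depends only on the Lipschitz and ellipticity constants. Put $f=h\nu\cdot A\nabla u|_\Sigma$. Rescaling gives, for $x\in\Sigma$,
\begin{equation}\label{e:necas}
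h\int_{\Sigma\cap B(x,h)}|f|^2\lesssim\int_{B(x,2h)}|u|^2+|hDu|^2+|v|^2.
\end{equation}
In particular $f\in L^2(\Sigma)$, and on $\R^n$ we have
\begin{equation}\label{e:jump}
Pu=v-hf\delta_\Sigma.
\end{equation}
The following lemma controls the contribution of the last term.

\begin{lem}\label{l:main}
Under the hypotheses of Proposition \ref{p:main}, with any $\tau_0\ge1$, for every $N$ we have
\[
\im\langle W(f\delta_\Sigma),Wu\rangle+h^{3/2}\|W(f\delta_\Sigma)\|_{H_h^{-1}}^2\le Ch^{-2}e^{C\tau}\|v\|^2+Ch^N\|u\|_{H_h^1}^2.
\]
\end{lem}

Its proof uses a model problem on $\R^{n-1}_{x'}\times\R_t$, with dual variables $(\eta,\zeta)$ and $\bD=(hD_{x'},D_t)$. Let $\mathcal A_0(x')$ be a real symmetric matrix and $\kappa_0(x')$ a function, both uniformly positive and in $C^\alpha(\R^{n-1})$. Complete the square:
\[
p_0(x',\eta,\zeta):=\mathcal A_0(\eta,\zeta)\cdot(\eta,\zeta)-\kappa_0=a_0(x')\big((\zeta-\zeta_0(x',\eta))^2-r(x',\eta)\big).
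\]
The function
\[
E(t)=E(x',\eta;t)=\mathbf 1_{t\ge0}\,e^{i\zeta_0t}\,\frac{\sin(t\sqrt r)}{a_0\sqrt r}
\]
is entire in $r$ and satisfies $p_0(x',\eta,D_t)E=-\delta_0$.

Take $\chi_0\in C^\infty(\R;[0,1])$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\chi_\ell=\chi_0(\ell^2r)^2$ for $\ell\ge L$. Let $\Psi=\psi_\Lambda(hD_{x'})$, where $\psi_\Lambda\in C_c^\infty(\R^{n-1};[0,1])$ equals $1$ for $|\eta|\le\Lambda$. For $N_1>0$ and functions supported in $t\ge0$, put
\[
\varpi(t)=(1+t/L)^{-N_1},\qquad\tn\bu=\|\varpi\bu\|+\|\varpi\bD\bu\|.
\]

\begin{lem}\label{l:model}
Fix $N_1$, and fix $\Lambda$ sufficiently large. Suppose that $\bu\in H^1(\R^n)$ and $e=(e_0,e_1)\in L^2(\R^n)$ vanish for $t<0$, that $\bff\in L^2(\R^{n-1})$, and that
\begin{equation}\label{e:model}
\bD\cdot\mathcal A_0\bD\bu-\kappa_0\bu=-\bff\,\delta_0(t)+e_0+\bD\cdot e_1.
\end{equation}
Then
\begin{gather}
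\sup_{0\le t\le L}\|\Psi\bu(t)-\Op(\chi_LE(t))\bff\|\lesssim L^{C_n}\big(h^\alpha\tn\bu+\|\varpi e\|\big),\label{e:rep}\\
\tn\bu+\|\Psi\bff\|\lesssim L^{C_n}\big(\|\Op(\chi_L)\bff\|+\|\varpi e\|+L^{-N_1}\|\bu\|\big).\label{e:layer}
\end{gather}
\end{lem}

\begin{proof}
Put $\mathcal E=h^\alpha\tn\bu+\|\varpi e\|$ and let $\ell\ge L$. Let $q(x',\eta;t')$, $t'\ge0$, be supported in $\supp\psi_\Lambda$, and continuous and piecewise smooth in $t'$. Suppose that $q(t')$ and $\partial_{t'}q(t')$ are $O(\ell^{C_n}e^{-t'/2\ell})$ in the norm $\|\cdot\|_{0,n+1}$ of the Appendix. Test \eqref{e:model} against $\Op(q(t'))^*\phi$ for arbitrary $\phi\in L^2(\R^{n-1})$. With $q^\flat=(\eta q,-D_{t'}q)$ this gives
\[
\int_0^\infty\!\big(\Op(q^\flat)\cdot\mathcal A_0\bD\bu-\Op(q)\kappa_0\bu\big)dt'=-\Op(q(0))\bff+\int_0^\infty\!\big(\Op(q)e_0+\Op(q^\flat)\cdot e_1\big)dt'.
\]
Move $\mathcal A_0$ and $\kappa_0$ into the symbols using Lemma \ref{l:calc}, and integrate by parts in $t'$ using $\bu(0)=0$. Since $\varpi(\ell)\le(1+t'/\ell)^{N_1}\varpi(t')$, we obtain
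\begin{equation}\label{e:test}
\int_0^\infty\Op\big(p_0(x',\eta,-D_{t'})q\big)\bu\,dt'=-\Op(q(0))\bff+O_{L^2}\big(\ell^{C_n}\varpi(\ell)^{-1}\mathcal E\big).
\end{equation}

For large $\Lambda$ we have $\psi_\Lambda=1$ on $\supp\chi_\ell$. On $\supp\chi_\ell$ we have $r\ge-2\ell^{-2}$, and on $\supp(\psi_\Lambda-\chi_\ell)$ we have $\varkappa:=\sqrt{-r}\ge1/\ell$. So for $0<t\le\ell$ the following three choices of $q$ are admissible:
\begin{gather*}
q_1=-\chi_\ell E(t-t'),\qquad q_2=(\psi_\Lambda-\chi_\ell)e^{i\zeta_0(t-t')}\frac{e^{-\varkappa|t-t'|}-e^{-\varkappa(t+t')}}{2a_0\varkappa},\\
q_3=(\psi_\Lambda-\chi_\ell)e^{-i\zeta_0t'-\varkappa t'}.
\end{gather*}
The operator $p_0(x',\eta,-D_{t'})$ maps them to $\chi_\ell\delta_t$, $(\psi_\Lambda-\chi_\ell)\delta_t$, and $0$ respectively, and $q_2(0)=0$. Thus \eqref{e:test} gives
\begin{equation}\label{e:rep2}
\|\Psi\bu(t)-\Op(\chi_\ell E(t))\bff\|+\|\Psi\bff-\Op(\chi_\ell)\bff\|\lesssim\ell^{C_n}\varpi(\ell)^{-1}\mathcal E.
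\end{equation}
Taking $\ell=L$ proves \eqref{e:rep}.

Taking $\ell=L+t$ instead, and noting that $\Op(\chi_\ell E(t))=\Op(\chi_\ell E(t))\Psi$, we find $\varpi(t)\|\Psi\bu(t)\|\lesssim L^{C_n}(\|\Psi\bff\|+\mathcal E)$ for $t\le L^2$. For $t\ge L^2$ we have $\varpi\le L^{-N_1}$. Hence
\[
\|\varpi\bu\|\le CL^{C_n}(\|\Psi\bff\|+\mathcal E)+\Lambda^{-1}\|\varpi\bD\bu\|+L^{-N_1}\|\bu\|.
\]
Testing \eqref{e:model} against $\varpi^2\bu$, and using $|\varpi'|\le\varpi$, gives $\|\varpi\bD\bu\|\le C'(\|\varpi\bu\|+\|\varpi e\|)$, with $C'$ depending only on $\mathcal A_0$ and $\kappa_0$. Take $\Lambda\ge2C'$. Bound $\|\Psi\bff\|$ by \eqref{e:rep2} with $\ell=L$, and absorb the term $h^\alpha L^{C_n}\tn\bu$. This proves \eqref{e:layer}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:main}]
We may assume $N\ge1$. Put $\cS=h^{-1/2}e^{C\tau}\|v\|+h^N\|u\|_{H_h^1}$, and let $N_1$ be large depending on $N$, $\delta$, and $G$. By \eqref{e:necas}, $\|f\|\lesssim h^{-1/2}(\|u\|_{H_h^1}+\|v\|)$. Also $e^{C\tau}$ is at most a fixed power of $1/h$. So terms carrying a factor $h^{N_1}$, $L^{-N_1}$, or $O(h^\infty)$ contribute $O(\cS)$ to linear expressions and $O(\cS^2)$ to quadratic ones. We call such terms negligible.

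\smallskip\noindent\emph{1. Localization.}
Let $\psi\in C_c^\infty(\R^n_\xi;[0,1])$ equal $1$ near the projection of $\supp G$. Put $w_+=\psi e^{\tau G}$, $w_-=\psi$, and $W_\pm=\Op(w_\pm)$. Then $W=W_++1-W_-$, and $(1-W_-)(W_+-W_-)$ is smoothing and $O(h^\infty)$. Hence $W^*W=W_+^*W_++1-W_-^2$ up to such an operator. Since $\langle f\delta_\Sigma,u\rangle=0$,
\[
\langle W(f\delta_\Sigma),Wu\rangle=\langle W_+(f\delta_\Sigma),W_+u\rangle-\langle W_-(f\delta_\Sigma),W_-u\rangle+O(\cS^2).
\]
By the trace inequality, $h\|W(f\delta_\Sigma)\|_{H_h^{-1}}^2\lesssim h\|W_+(f\delta_\Sigma)\|^2+\|f\|^2$.

Cover $\Sigma$ by finitely many cylinders $\mathcal C_j\subset\cU\cap B(0,R_1)$, $j\ge1$. We choose them so that, after a rigid motion, $\mathcal C_j=\{|x'|<r_j,\ |x_n|<r_j\}$ and $\Omega\cap\mathcal C_j=\{x_n>\gamma(x')\}\cap\mathcal C_j$, where $\gamma\in C_c^s(\R^{n-1})$ and $|\gamma|<r_j/2$. Take $\omega_j\in C^\infty(\R^n;[0,1])$, $j\ge0$, whose zero sets cover $\R^n$, such that $\omega_0$ is compactly supported and equals $1$ near $\Sigma$, and $1-\omega_j\in C_c^\infty(\mathcal C_j)$ for $j\ge1$. Put
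\[
\vartheta_j=h^{N_1\omega_j}\Big(\sum_ih^{2N_1\omega_i}\Big)^{-1/2}.
\]
Then $\sum\vartheta_j^2=1$, $\vartheta_j$ is comparable to $h^{N_1\omega_j}$, and all its derivatives are $O_*(\vartheta_j)$. The last property lets us treat each cylinder separately.

The terms with $j=0$ are negligible. Fix $j\ge1$, drop it from the notation, and put $I_\pm=\langle\vartheta W_\pm(f\delta_\Sigma),\vartheta W_\pm u\rangle$. Since $h^{1/2}L^{C_n}\to0$, it suffices to find $\cY\ge0$ with
\begin{gather}
\im(I_+-I_-)\le-L^{-C_n}\cY^2+L^{C_n}\cS^2,\label{e:goal1}\\
h\|\vartheta W_+(f\delta_\Sigma)\|^2+\|\vartheta f\|^2\lesssim L^{C_n}(\cY^2+\cS^2).\label{e:goal2}
\end{gather}

\smallskip\noindent\emph{2. Reduction to the model problem.}
Take $\theta\in C_c^\infty(\mathcal C)$ equal to $1$ near $\supp(1-\omega)$, so that $(1-\theta)\vartheta=O(h^{N_1})$. Take a real $\theta_1\in C_c^\infty(|x'|<r_j)$ equal to $1$ near the projection of $\supp\theta$. Write
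\[
x=(x',\gamma(x')+ht),\qquad x_0=(x',\gamma(x')),\qquad\xi=(\eta-\zeta\nabla\gamma(x'),\zeta),
\]
and put
\[
\tilde u(x',t)=(\theta\vartheta u)(x),\qquad\tilde f(x')=(1+|\nabla\gamma|^2)^{1/2}(\theta\vartheta f)(x_0).
\]
Define $\mathcal A(x',t)$ by $\mathcal A(\eta,\zeta)\cdot(\eta,\zeta)=\kappa(x)|\xi|_{g(x)}^2$. It is $C^\sigma$ in $x'$ uniformly in $t$. By \eqref{e:jump},
\begin{equation}\label{e:flat}
\bD\cdot\mathcal A\bD\tilde u-z\kappa\tilde u=-\tilde f\delta_0(t)+h\big(\bD\cdot b_1\tilde u+b_2\cdot\bD\tilde u+b_3\tilde u\big)+\tilde v.
\end{equation}
The $b_i$ come from commuting $P$ with $\vartheta$, and are $O_*(1)$ in $C^\sigma_{x'}$ uniformly in $t$. The term $\tilde v$ collects $\theta\vartheta v$ and the negligible commutator with $\theta$, so $\|\tilde v\|\lesssim\cS$.

Let $\mathcal A_0,\kappa_0$ be the values of $\mathcal A,\kappa$ at $t=0$. For $|x'|<r_j$ and fixed $\eta$, the covector $\xi$ runs through a line in the direction $\nu(x_0)$ as $\zeta$ increases. When $r\ge0$, the chord of this line is $|\zeta-\zeta_0|\le\sqrt r$. Put
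\[
\Gamma_0(x',\eta)=\max_\zeta G(x_0,\xi).
\]
This function is continuous and compactly supported in $\eta$. Choose $\Gamma\in C_c^\infty(\R^{2n-2})$ with $0\le\Gamma\le T'$, and with $|\Gamma-\Gamma_0|\le\eps_1$ for $|x'|<r_j$. Define
\[
B=\Op(e^{\tau\Gamma}),\qquad\bu=B\tilde u,\qquad\bff=B\tilde f,\qquad\cY=\tn\bu+\|\bff\|,
\]
where $B$ acts in $x'$ only. By Lemma \ref{l:weight} and \eqref{e:small}, for every $b\in C^\sigma(\R^{n-1})$,
\begin{equation}\label{e:B}
B^{-1}=O_*(1),\qquad B\bD B^{-1}=\bD+O(h^c),\qquad BbB^{-1}=b+O(h^c\|b\|_{C^\sigma}),
\end{equation}
with bounds in the operator norm on $L^2(\R^{n-1})$. Moreover $\mathcal A-\mathcal A_0$ and $z\kappa-\kappa_0$ are bounded, and are $O(h^c)$ for $t\le L^2$. The region $t\ge L^2$ is negligible after multiplication by $\varpi$. So applying $B$ to \eqref{e:flat} gives \eqref{e:model} with
\begin{equation}\label{e:e}
\|\varpi e\|\lesssim h^c\tn\bu+\cS.
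\end{equation}

Take $\Lambda$ so large that $\psi_\Lambda=1$ near the supports in $\eta$ of $\Gamma$ and of $\psi(\xi)$. Then $\|(1-\Psi)\bff\|\lesssim\|\tilde f\|$. Since $\vartheta$ is comparable to a constant on balls of radius $2h$, summing \eqref{e:necas} and using \eqref{e:B} gives
\begin{equation}\label{e:ftilde}
\|\vartheta f\|+\|\tilde f\|\lesssim\tn{\tilde u}+\cS\lesssim L\tn\bu+\cS.
\end{equation}
Combining this with \eqref{e:layer} and \eqref{e:e}, and absorbing $h^cL^{C_n}\tn\bu$, we get
\begin{equation}\label{e:Y}
\cY\lesssim L^{C_n}\big(\|\Op(\chi_L)\bff\|+\cS\big).
\end{equation}

\smallskip\noindent\emph{3. The weights in the new coordinates.}
The kernel of $\vartheta W_\pm\vartheta^{-1}$ is $h^{-n}\check w_\pm(x,Y)\vartheta(x)/\vartheta(y)$, where $Y=(x-y)/h$ and the check denotes the inverse Fourier transform in $\xi$. Its part in $|Y|\ge L/C$ is negligible. Write $y=(y',\gamma(y')+ht')$. Let $W_\pm(t,t')$ be the operator on $L^2(\R^{n-1})$ whose kernel is the one above multiplied by $h\theta_1(x')$. Then
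\begin{equation}\label{e:I}
I_\pm=\int_{-L/2}^{L/2}\int_0^L\big\langle W_\pm(t,0)\tilde f,\,W_\pm(t,t')\tilde u(t')\big\rangle\,dt'dt+O(\cS^2).
\end{equation}
We claim that, for $t$ and $t'$ in these ranges,
\begin{equation}\label{e:transfer}
W_\pm(t,t')B^{-1}=\Op(k_\pm(t-t'))+O(h^c),\qquad k_\pm(t)=\frac{\theta_1e^{-\tau\Gamma}}{2\pi}\int e^{it\zeta}w_\pm(x_0,\xi)\,d\zeta.
\end{equation}

Indeed, Taylor expansion of $1/\vartheta(y)$ about $x$ to high order replaces $\check w_\pm\vartheta(x)/\vartheta(y)$ by the transform of $w_\pm+hw_\pm'$, where all $\xi$ derivatives of $w_\pm'$ are $O_*(e^{\tau G})$ over $\cU$. The error has as high a power of $h$ as we like. Next, Taylor expansion of $\gamma$ gives
\[
Y_n=\nabla\gamma(x')\cdot Y'+t-t'+hQ(x',Y')+O(h^\sigma|Y'|^s),
\]
where $Q$ is a polynomial in $Y'$ with bounded coefficients. Over $\cU$, our transform and its $Y_n$ derivatives are $O_*(e^{\tau T'}\langle Y'\rangle^{-m})$ for every $m$. So by Schur's test, at a cost of $O_*(h^\sigma e^{\tau T'})$, we may drop the last term and then expand in powers of $hQ$ to a finite order greater than $\sigma$.

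Multiplication by $Y'$ corresponds to differentiation in $\eta$, and $\partial_{Y_n}$ corresponds to multiplication by $i\zeta$. Also $|x-x_0|\le hL$. We conclude that
\[
W_\pm(t,t')=\Op\big(e^{\tau\Gamma}k_\pm(t-t')+hLk'\big)+O_*(h^\sigma e^{\tau T'}),
\]
where $k'$ is measurable in $x'$, and all $\eta$ derivatives of $e^{\tau\Gamma}k_\pm$ and of $k'$ are $O_*(|\theta_1|e^{\tau\Gamma_0})$. By \eqref{e:slack} this is $O_*(L^{1/10}e^{\tau\Gamma})$. Now \eqref{e:transfer} follows from Lemma \ref{l:weight}(ii), \eqref{e:small}, and $B^{-1}=O_*(1)$.

Since $h\|\vartheta W_+(f\delta_\Sigma)\|^2=\int_{|t|\le L/2}\|W_+(t,0)\tilde f\|^2dt+O(\cS^2)$, the estimates \eqref{e:transfer} and \eqref{e:ftilde} prove \eqref{e:goal2}.

\smallskip\noindent\emph{4. The sign.}
All the symbols which remain are $O(L^{C_n})$ in the norm $\|\cdot\|_{\alpha,n+1}$. By Lemma \ref{l:calc}, we may compose them and take adjoints at the level of symbols, with errors $O(h^\alpha L^{C_n})$. Insert \eqref{e:transfer} into \eqref{e:I}, write $\Op(k_\pm)=\Op(k_\pm)\Psi$, and use \eqref{e:rep} and \eqref{e:e}. Extend the $t$ integral of $k_\pm(t)\overline{k_\pm(t-t')}$ to $\R$, at a cost of $O(h^\infty)$, and evaluate it by Plancherel's formula. The result is
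\begin{equation}\label{e:form}
I_+-I_-=\big\langle\Op(\theta_1^2\chi_Le^{-2\tau\Gamma}J)\bff,\bff\big\rangle+O\big(L^{C_n}(h^c\cY^2+\cS\cY+\cS^2)\big),
\end{equation}
where
\[
J=\int_0^L\check\beta(t')\overline{E(t')}\,dt',\qquad\beta(\zeta)=(w_+^2-w_-^2)(x_0,\xi)=e^{2\tau G(x_0,\xi)}-1.
\]
Here $\check\beta(t')=O_*(e^{2\tau\Gamma_0}\langle t'\rangle^{-m})$ for every $m$. If $r\ge0$, we may therefore extend the integral to $\infty$. Since $\beta$ is real, Fourier inversion gives, up to $O(h^\infty)$,
\[
-\im J=\frac{\beta(\zeta_0-\sqrt r)-\beta(\zeta_0+\sqrt r)}{4a_0\sqrt r}=-\frac1{4a_0}\int_{-1}^1\beta'(\zeta_0+\varsigma\sqrt r)\,d\varsigma.
\]
By \eqref{e:G}, $-\beta'\gtrsim\tau e^{2\tau G}$ on the chord. Since $G$ is Lipschitz, it is within $O(1/\tau)$ of its maximum over the chord for $\varsigma$ in an interval of length $1/\tau$. So the last assertion of Lemma \ref{l:escape} gives $-\im J\gtrsim e^{2\tau(\Gamma_0-\eps_1)}$.

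If $-2L^{-2}\le r\le0$, then $E(t')=e^{i\zeta_0t'}t'/a_0+O(L^{-2}t'^3)$ on $[0,L]$, and hence
\[
-\im J=-\beta'(\zeta_0)/(2a_0)+O_*(L^{-2}e^{2\tau\Gamma_0}).
\]
By continuity from $r=0$, the first term is $\gtrsim e^{2\tau(\Gamma_0-2\eps_1)}$. By \eqref{e:slack}, it dominates the second. In both cases,
\[
\Xi:=-e^{-2\tau\Gamma}\im J\ge L^{-1}\qquad\text{on }\supp(\theta_1\chi_L).
\]

Put $m_\pm=\theta_1\chi_0(L^2r)\,\Xi^{\pm1/2}$. These symbols are again $O(L^{C_n})$. So \eqref{e:form} gives
\[
\im(I_+-I_-)=-\|\Op(m_+)\bff\|^2+O\big(L^{C_n}(h^c\cY^2+\cS\cY+\cS^2)\big).
\]
On the other hand, $m_-m_+=\theta_1^2\chi_L$, and $(1-\theta_1^2)\bff$ is negligible. Therefore
\[
\|\Op(\chi_L)\bff\|\lesssim L^{C_n}\big(\|\Op(m_+)\bff\|+h^\alpha\cY+\cS\big).
\]
By \eqref{e:Y}, it follows that $\cY\lesssim L^{C_n}(\|\Op(m_+)\bff\|+\cS)$. This proves \eqref{e:goal1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
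Each coefficient $b$ of $P$ is the sum of a smooth function with bounded derivatives and a $C^s$ function compactly supported in $\cU$. Apply Lemma \ref{l:weight} with exponent $s$. Since $O_*(h^se^{\tau T'})=o(h)$ by \eqref{e:small},
\[
WbW^{-1}=b-ih\tau\nabla b\cdot\Op(\partial_\xi G)+o(h),\qquad WhDW^{-1}=hD+ih\tau\Op(\partial_xG)+o(h).
\]
By the same lemma, this also holds when $g\in C^1$ and $\tau$ is bounded. (Lemma \ref{l:main} applies in that case too, as its proof used only that $g$ is Lipschitz and $C^\sigma$.) Thus, as operators $H_h^1\to H_h^{-1}$,
\begin{equation}\label{e:conj}
P_W:=WPW^{-1}=P+ih\tau H+o(h),
\end{equation}
where
\[
H=\Op(\partial_xG)\cdot AhD+hD\cdot A\Op(\partial_xG)-hD\cdot\big(\nabla A\cdot\Op(\partial_\xi G)\big)hD+\nabla\kappa\cdot\Op(\partial_\xi G).
\]
The principal symbol of $H$ is $H_pG$.

By \eqref{e:G} and \eqref{e:char}, $-\re H_pG-2(1-\eps)\kappa\ge2\eps\kappa$ where $p=0$ and $x\in\overline\Omega$. By compactness, and the ellipticity of $p$ at infinity, there are $c_1,C_1>0$ and a real $\phi\in C_c^\infty(\operatorname{int}\mathcal O)$ such that
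\[
-\re H_pG-2(1-\eps)\kappa+C_1\langle\xi\rangle^{-2}|p|^2+C_1\phi^2\ge4c_1\langle\xi\rangle^2.
\]
It follows that, for all $U\in H^1(\R^n)$,
\begin{equation}\label{e:garding}
-\re\langle HU,U\rangle-2(1-\eps)\langle\kappa U,U\rangle+C_1\|P(1)U\|_{H_h^{-1}}^2+C_1\|\phi U\|^2\ge2c_1\|U\|_{H_h^1}^2.
\end{equation}
Indeed, for smooth coefficients this is G\aa rding's inequality. Replacing $A$ and $\kappa$ by smooth functions close to them in $C^1$ changes the symbol and the quadratic form by arbitrarily small multiples of $\langle\xi\rangle^2$ and $\|U\|_{H_h^1}^2$, uniformly in $h$.

Take $U=Wu$. Since $u$ vanishes in $\mathcal O$, we have $\|\phi U\|=O(h^\infty)\|U\|$. Also $P(1)=P_W+O(h\tau)$. Because $\im A\le0$,
\[
-\im\langle PU,U\rangle\ge-2(1-\eps)h\tau\langle\kappa U,U\rangle-Ch\|U\|_{H_h^1}^2.
\]
For $\tau_0$ large enough, \eqref{e:conj} and \eqref{e:garding} now give
\[
c_1\tau\|U\|_{H_h^1}^2\le-h^{-1}\im\langle P_WU,U\rangle+C\tau\|P_WU\|_{H_h^{-1}}^2.
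\]
By \eqref{e:jump}, $P_WU=Wv-hW(f\delta_\Sigma)$. Since $C\tau h^2\le h^{3/2}$, Lemma \ref{l:main} yields
\[
c_1\tau\|U\|_{H_h^1}^2\le Ch^{-1}e^{C\tau}\|v\|\,\|U\|+Ch^{-2}e^{C\tau}\|v\|^2+Ch^N\|u\|_{H_h^1}^2.
\]
By Lemma \ref{l:weight}, $\|u\|_{H_h^1}\le Ce^{C\tau}\|U\|_{H_h^1}$, with $C$ independent of $N$. For large $N$ the last term can therefore be absorbed, and the Proposition follows.
\end{proof}

To deduce the Theorem, choose $\eps$ so small that $M(T+2\eps)\le(1-\eps)(s-1)$. For $\lambda$ in \eqref{e:region} put
\[
h=1/\re\lambda,\qquad z=(h\lambda)^2,\qquad\tau=\max\big(\tau_0,|\im\lambda|/(1-\eps)\big).
\]
Then \eqref{e:range} holds once $\re\lambda$ is large. So $\Delta_F-\lambda^2=h^{-2}\kappa^{-1}P$ is injective, hence invertible, and its inverse has norm at most $Che^{C\tau}$. This gives \eqref{e:res}. If $g$ is only $C^1$ and $|\im\lambda|\le M$, then $\tau$ is bounded and the same argument applies.

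\section{Nontrapping metrics with resonances on the critical curve}\label{s:3}

Let $\mathcal O=\emptyset$, and in polar coordinates let
\[
g=dr^2+f(r)^2g_{S^{n-1}},\qquad f(r)=re^{Q(r)/(n-1)},\qquad Q=\sum_{k\ge1}Q_k,
\]
where
\[
Q_k(r)=\frac{\epsilon_k}{2\mu_k}\,\psi\Big(\frac{1-r}{l_k}\Big)\sin(2\mu_kr),\qquad\epsilon_k=\mu_k^{1-s},\qquad l_k=|\log\epsilon_k|^{-2}.
\]
Here $\psi\in C_c^\infty((1,2))$, $\int\psi=1$, and $\mu_k\to\infty$ so quickly that the $Q_k$ are supported in disjoint subintervals of $(1/2,1)$. The $Q_k$ are bounded in $C^s$, so $g\in C^s$. Moreover $g$ is smooth away from the unit sphere $K$, and Euclidean outside it. Each $Q_k$ is a weak Bragg mirror tuned to the frequency $\mu_k$. Coefficients oscillating at a sequence of tuned frequencies are a familiar source of counterexamples; see Castro and Zuazua \cite{cz}.

\begin{prop}\label{p:sharp}
If $\mu_1$ is large and $\mu_k$ increases sufficiently quickly, then $g$ is nontrapping, $T=2$, and there are resonances
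\[
\lambda_k=\mu_k-i\frac{s-1}2\log\mu_k-i\log\log\mu_k+O(1).
\]
\end{prop}

\begin{proof}
Put $q=Q'$, which is uniformly small when $\mu_1$ is large. Along any geodesic, $j^2=f^2(1-\dot r^2)$ is constant, and
\[
\frac{d^2}{dt^2}\frac{r^2}2=1+\frac{rq}{n-1}(1-\dot r^2)=1+\frac{rq}{n-1}\frac{j^2}{f^2}.
\]
This is at least $1/2$, so $g$ is nontrapping. Suppose a geodesic with endpoints on $K$ attains its least radius $r_0$ at $t=0$. Then $|j|=f(r_0)\le2r_0$, so the right side is at least $1-r_0^2/2$. Thus $r^2\ge r_0^2+(1-r_0^2/2)t^2$, and $|t|\le1$ on the geodesic. Diameters have length $2$, so $T=2$.

Radial solutions of $\Delta_gu=\lambda^2u$ satisfy
\[
u''+\Big(\frac{n-1}r+q\Big)u'+\lambda^2u=0.
\]
Let $u_+$ and $u_-$ be $r^{1-n/2}H^{(1)}_{n/2-1}(\lambda r)$ and $r^{1-n/2}H^{(2)}_{n/2-1}(\lambda r)$. Write the solution which is regular at $0$ as $u=au_++bu_-$, $u'=au_+'+bu_-'$, with $a=b=1$ for $r\le1/2$. Then $b(1)$ is holomorphic in $\re\lambda>0$. Its zeros give outgoing solutions, and so they are resonances. Variation of parameters and Hankel's asymptotics \cite[Chapter 7]{o} give, with $\phi_n=(n-1)\pi/4$,
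\begin{equation}\label{e:system}
a'=-\frac q2\big(a-e^{-2i(\lambda r-\phi_n)}b\big),\qquad b'=\frac q2\big(e^{2i(\lambda r-\phi_n)}a-b\big),
\end{equation}
up to a factor $1+O(\lambda^{-1})$ in each of the four terms.

Suppose $\mu_1,\dots,\mu_{k-1}$ have been chosen. Just to the right of the supports of $Q_1,\dots,Q_{k-1}$, we have
\begin{equation}\label{e:wkb}
a=1+O(\lambda^{-1}),\qquad b=1+O(\lambda^{-1})\qquad\text{for }|\im\lambda|\le s\log\re\lambda.
\end{equation}
Indeed, up to that point the coefficients are smooth. So for every $N$ there are WKB solutions $f^{(1-n)/2}e^{\pm i\lambda r}(1+\sum_{m=1}^Nc_m^\pm(r)\lambda^{-m})$ on $r\ge1/2$, which in this range of $\lambda$ differ from exact solutions by $O(|\lambda|^{C-N})$, with $C$ independent of $N$. On each interval where $Q=0$, they agree to the same order with Hankel's series, up to a constant factor $1+O(\lambda^{-1})$. This gives \eqref{e:wkb}.

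For the moment omit all $Q_m$ with $m>k$. Define $\zeta_k$, with $0\le\re\zeta_k<\pi$, by
\[
\tfrac14\epsilon_kl_k\,e^{2i(\zeta_k-\phi_n)}=-1,\qquad\text{so that}\qquad\im\zeta_k=-\tfrac12\log\frac4{\epsilon_kl_k}.
\]
Let $\lambda=\mu_k+\zeta$ with $|\zeta-\zeta_k|\le1$, and let $\mu_k\to\infty$. On $\supp Q_k$ we have $e^{2i\zeta r}=e^{2i\zeta}(1+o(1))$, because $|\zeta|l_k\to0$. Also
\[
\int|Q_k'|\,dr=O(\epsilon_kl_k),\qquad\int Q_k'e^{2i\mu_kr}dr=\epsilon_kl_k\big(\tfrac12+o(1)\big).
\]
So on $\supp Q_k$ the coefficient of $a$ in the second equation of \eqref{e:system} is $O(1)$ in $L^1$, and the other three coefficients are $o(1)$ in $L^1$. By \eqref{e:wkb} and Gronwall's inequality, $a=1+o(1)$ there, and
\[
b(1)=1+\frac12\int Q_k'e^{2i(\lambda r-\phi_n)}dr+o(1)=1-e^{2i(\zeta-\zeta_k)}+o(1).
\]
Fix $\mu_k$ so large that the error is less than half the minimum of $|1-e^{2i(\zeta-\zeta_k)}|$ on $|\zeta-\zeta_k|=1$.

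Finally, $b(1)$ depends continuously on $q\in L^1$, uniformly for $\lambda$ in compact sets. If the later $\mu_m$ are large enough, restoring the omitted terms keeps the error below that minimum. By Rouch\'e's theorem, $b(1)$ has a zero within distance $1$ of $\mu_k+\zeta_k$.
\end{proof}

The same proof works if $\epsilon_k$ is any sufficiently small and rapidly decreasing sequence, and each $\mu_k$ is chosen afterwards, as large as we please. The metric is then $C^1$ and nontrapping, with resonances at $\mu_k+O(|\log\epsilon_k|)$. So the strips in the last assertion of the Theorem cannot be replaced by any prescribed region whose depth tends to infinity.

\appendix
\section{Pseudodifferential calculus for H\"older symbols}

We work on $\R^d$. The operator $\Op(a)$ has kernel $h^{-d}\check a(x,(x-y)/h)$, where $\check a(x,Y)=(2\pi)^{-d}\int e^{iY\cdot\xi}a(x,\xi)\,d\xi$. Unless stated otherwise, symbols are supported in a fixed ball in $\xi$. With $C^0$ understood as $L^\infty$, put
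\[
\|a\|_{\varrho,N}=\max_{|\mu|\le N}\sup_\xi\|\partial_\xi^\mu a(\cdot,\xi)\|_{C^\varrho}.
\]
Errors are measured in the operator norm on $L^2$. The first lemma is standard (compare \cite{t}).

\begin{lem}\label{l:calc}
We have $\|\Op(a)\|\lesssim\|a\|_{0,d+1}$. If $\varrho>0$ and $N>d+\varrho$, then
\begin{equation}\label{e:comp}
\Op(a)\Op(b)=\sum_{|\mu|<\varrho}\frac{h^{|\mu|}}{\mu!}\Op(\partial_\xi^\mu a\,D_x^\mu b)+O\big(h^\varrho\|a\|_{0,N}\|b\|_{\varrho,N}\big),
\end{equation}
and this also holds for $b=b(x)\in C^\varrho$. If in addition $\varrho\le1$, then $\Op(a)^*=\Op(\bar a)+O(h^\varrho\|a\|_{\varrho,N})$. If $b=b(x)$ has bounded and uniformly continuous gradient, then the expansion through $|\mu|=1$ has error $o(h)\|a\|_{0,d+2}$.
\end{lem}

\begin{proof}
Integration by parts gives $\|\check a(\cdot,Y)\|_{C^\varrho}\lesssim\|a\|_{\varrho,N}\langle Y\rangle^{-N}$, so the first bound is Schur's test. The kernel of the product is
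\[
h^{-2d}\int\check a\big(x,(x-y)/h\big)\,\check b\big(y,(y-y_1)/h\big)\,dy.
\]
Expand $\check b$ in its first argument about $x$. The Taylor polynomial gives the sum in \eqref{e:comp}. The remainder carries a factor $|x-y|^\varrho$, or $o(|x-y|)$ in the last case, and Schur's test applies. The adjoint has kernel $h^{-d}\check{\bar a}(y,(x-y)/h)$, and we replace its first argument by $x$ in the same way.
\end{proof}

\begin{lem}\label{l:weight}
Let $\Gamma\in C_c^\infty(\R^{2d})$ be real, let $1\le\tau\le C\log(1/h)$, and put $W=\Op(e^{\tau\Gamma})=1+\Op(e^{\tau\Gamma}-1)$. For small $h$ the following hold.
\begin{enumerate}
\item[(i)] $W$ is invertible, and $W^{-1}=\Op(e^{-\tau\Gamma})(1+O_*(h))$.
\item[(ii)] If $a$ is measurable in $x$ and $\partial_\xi^\mu a=O_*(e^{\tau\Gamma})$ for every $\mu$, then $\Op(a)W^{-1}=\Op(e^{-\tau\Gamma}a)+O_*(h)$. In particular, $WhDW^{-1}=hD+ih\tau\Op(\partial_x\Gamma)+O_*(h^2)$.
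\item[(iii)] If $b\in C^\varrho(\R^d)$, and $0\le\Gamma(x,\xi)\le T'$ for $x$ within a fixed distance of $\supp b$, then
\[
WbW^{-1}=b-ih\tau\nabla b\cdot\Op(\partial_\xi\Gamma)+O_*\big((h^2+h^\varrho e^{\tau T'})\|b\|_{C^\varrho}\big),
\]
where the middle term is omitted if $\varrho\le1$. Without the hypothesis on $\Gamma$, the error is $O_*(h^2)$ if $b$ is smooth with bounded derivatives. It is $o(h)$ if $\tau$ is bounded and $\nabla b$ is bounded and uniformly continuous.
\end{enumerate}
\end{lem}

\begin{proof}
Apply \eqref{e:comp} with right factor $e^{\mp\tau\Gamma}-1$ and with $\varrho$ large. Since $e^{\tau\max|\Gamma|}$ is at most a fixed power of $1/h$, the remainder is $O(h^2)$. In each term with $\mu\ne0$ the two exponentials cancel, so that term is $O_*(h^{|\mu|})$. This gives $\Op(e^{\pm\tau\Gamma})\Op(e^{\mp\tau\Gamma})=1+O_*(h)$, hence (i). It gives the first part of (ii) in the same way. For the second part, use $WhD=hDW+ih\tau\Op(e^{\tau\Gamma}\partial_x\Gamma)$.

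For (iii), write
\[
Wb=bW+\sum_{0<|\mu|<\varrho}\frac{h^{|\mu|}}{\mu!}(D^\mu b)\Op(\partial_\xi^\mu e^{\tau\Gamma})+\mathcal R,
\]
and treat the sum by (ii). Let $\mathbf 1$ be the indicator function of the given neighborhood of $\supp b$. The kernel of $\mathcal R$ vanishes unless $x$ or $y$ lies in $\supp b$, so $\mathcal R=\mathbf 1\mathcal R\mathbf 1+O(h^\infty\|b\|_{C^\varrho})$. By \eqref{e:comp} with $a=\mathbf 1(e^{\tau\Gamma}-1)$, we have $\mathbf 1\mathcal R=O_*(h^\varrho e^{\tau T'}\|b\|_{C^\varrho})$. By (i), $\mathbf 1W^{-1}=O_*(1)$. This proves the formula. For smooth $b$ take $\varrho$ large instead, and for bounded $\tau$ use the last assertion of Lemma \ref{l:calc}.
\end{proof}

\end{document}
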